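# Random Cayley graphs of finite simple groups are expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are absolute constants $k$ and $\varepsilon>0$ such that $k$ random elements of a non-abelian finite simple group $G$ give an $\varepsilon$-expander, with probability tending to $1$ as $|G|\to\infty$. This was known only for groups of Lie type of bounded rank. For alternating groups it solves an open problem stated by Breuillard, Green, Guralnick and Tao.

## 1. Introduction

Let $s=(s_1,\dots,s_k)$ be a tuple in a finite group $G$. We say that $s$ has *gap $\varepsilon$* in a unitary representation if
$$\sum_i\|s_iv-v\|^2\ge\varepsilon\|v\|^2$$
for every $v$ orthogonal to the $G$-invariant vectors. Gap $\varepsilon$ in $\ell^2(G)$ makes the Cayley graph an expander: $\sum_i|s_iF\setminus F|\ge\varepsilon|F|/4$ whenever $|F|\le|G|/2$.

**Theorem 1.** *There are absolute constants $k$ and $\varepsilon>0$ with the following property. If $G$ is a non-abelian finite simple group, then a uniformly random $s\in G^k$ has gap $\varepsilon$ in $\ell^2(G)$, with probability tending to $1$ as $|G|\to\infty$.*

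**Theorem 2.** *There are absolute constants $k$ and $\varepsilon>0$ such that, with probability tending to $1$, a random $k$-tuple in $S_n$ has gap $\varepsilon$ in every irreducible representation of dimension greater than $1$.*

In particular, the diameter and the lazy mixing time of the graphs in Theorem 1 have the optimal order $\log|G|$. For $A_n$ this is $n\log n$.

The constant $k$ is large and we have not computed it. The case $k=2$ remains open.

### Previous results

Kassabov [Ka], Kassabov–Lubotzky–Nikolov [KLN] and Breuillard–Green–Tao [BGT] proved that every non-abelian finite simple group has *some* expanding generating set of bounded size. The last of these papers uses random generators of the Suzuki groups, following Bourgain and Gamburd [BG].

Breuillard, Green, Guralnick and Tao [BGGT] then proved that random pairs expand in all simple groups of Lie type, with a gap depending on the rank. They state the question for random $k$-tuples in $A_n$ as an open problem. In bounded rank, Becker and Breuillard [BB] have since treated all generating sets over $\mathbb F_p$, for almost all primes $p$.

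Much less was known in unbounded rank.

- In any finite group, $O(\log|G|)$ random elements expand (Alon–Roichman [AR]).
- Boundedly many random permutations expand in their action on $d$-tuples, for fixed $d$ [FJRST] and for $d\le n^\alpha$ with a small constant $\alpha$ (Cassidy [Ca], with a near-optimal gap). The Cayley graph is the case $d=n$.
- Random pairs of permutations give diameter $n^2(\log n)^{O(1)}$ and mixing time $n^3(\log n)^{O(1)}$ (Helfgott–Seress–Zuk [HSZ]).
- In an $n$-dimensional classical group over $\mathbb F_q$, a set of $q^{O(1)}$ random elements gives diameter $q^2n^{O(1)}$ (Eberhard–Jezernik [EJ]).

### Method

In unbounded rank we use no product theorem. The proof has three ingredients.

1. It suffices to show that, in each irreducible representation of dimension $D$, at most $D^{1-c}$ eigenvalues of the walk are close to $1$. This is a density bound in the spirit of Sarnak and Xue [SX]. Boundedly many further random generators then remove these eigenvalues.
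2. Two tuples that differ by a suitable small perturbation of one generator cannot *both* expand badly. We run the same word in both tuples and show that the quotient of the two results must gain entropy, or rank. Bad tuples therefore form an error-correcting code, and so are rare.
3. When few points are being tracked, a single new random generator can be used many times. This reaches the scales that the second argument misses.

## 2. From a density bound to a gap

Logarithms are natural. The letters $c,C$ denote positive constants that may change from line to line, and "w.h.p." means with probability tending to $1$ as $|G|\to\infty$.

For a $k$-tuple $s$, put
$$\Delta_s=\sum_i(2-s_i-s_i^{-1}),\qquad \mu_s=1-\frac{\Delta_s}{4k}.$$
Thus $\mu_s$ is the step distribution of the lazy random walk. In any unitary representation, $0\le\mu_s\le1$ and $\langle\Delta_sv,v\rangle=\sum_i\|s_iv-v\|^2$.

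Let $\operatorname{tr}_\pi$ denote the trace in $\pi$ divided by $\dim\pi$. Let $N_\pi(s,\varepsilon)$ be the proportion of eigenvalues of $\pi(\Delta_s)$ that are at most $\varepsilon$. For a $G$-set $X$ we abbreviate the representation $\ell^2(X)$ to $X$. For $0<\varepsilon\le1$,
$$e^{-\varepsilon L}N_\pi(s,\varepsilon)\le\operatorname{tr}_\pi\mu_s^L\le N_\pi(s,\varepsilon)+e^{-\varepsilon L/4k}.\tag{1}$$
Appending elements to $s$ preserves a gap and does not increase $N_\pi$.

**Lemma 2.1.** *Let $\mathcal I$ be a set of nontrivial irreducible representations with $N_\pi(s,\varepsilon)\le(\dim\pi)^{-c}$ for all $\pi\in\mathcal I$, where $\varepsilon\le1$. Let $M=\lceil3/c\rceil$, and let $g_1,\dots,g_M\in G$ be independent and uniform. With probability at least $1-4\sum_{\pi\in\mathcal I}(\dim\pi)^{-2}$, the tuple $(s,g_1,\dots,g_M)$ has gap $\varepsilon/16M^2$ in every $\pi\in\mathcal I$.*

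*Proof.* Fix $\pi\in\mathcal I$, of dimension $D$. Let $P$ be the spectral projection of $\Delta_s$ for $[0,\varepsilon]$, and let $P_i=g_iPg_i^{-1}$. By Schur's lemma, $\mathbb EP_i$ is the scalar $\theta=N_\pi(s,\varepsilon)$. Averaging over $g_M,\dots,g_1$ in turn gives
$$\mathbb E\|P_1\cdots P_M\|_{HS}^2=D\theta^M\le D^{-2}.$$
So $\|P_1\cdots P_M\|<1/2$, except with probability at most $4D^{-2}$.

Suppose that a unit vector $v$ violates the asserted gap. Then $\|v-Pv\|$ and $\|v-g_i^{-1}v\|$ are at most $1/4M$. Hence $\|v-P_iv\|\le1/2M$ for each $i$, and so $\|P_1\cdots P_Mv\|\ge1/2$. ∎

Averaging a projection by Schur's lemma is also used, for direct powers, in [LuSh]. By Liebeck and Shalev [LiS1, LiS2],
$$\sum_{\dim\pi>1}(\dim\pi)^{-2}\to0\qquad(|G|\to\infty)\tag{2}$$
for symmetric groups and for quasisimple groups.

We also use Kesten's theorem [Ke]: the lazy random walk of length $L$ on the free group of rank two ends at the identity with probability at most $e^{-cL}$.

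## 3. Symmetric groups: three properties

In Sections 3–6, $G=S_n$ and $n$ is large. Let $X_d$ be the set of $d$-tuples of distinct points. Call $s$ *$(d,h,\varepsilon)$-expanding* if
$$\sum_i|s_iF\setminus F|\ge\varepsilon|F|\quad\text{for all }F\subseteq X_d\text{ with }|F|\le e^h.$$
This property is preserved when elements are appended to $s$. The next lemma is the standard Cheeger–Nash argument.

**Lemma 3.1.** *Let $s$ be a $(d,h,\varepsilon)$-expanding $k$-tuple, with $h\ge1$. Then $s$ is $(d',h,\varepsilon)$-expanding for $d\le d'\le n$. Moreover, for some $C=C(k,\varepsilon)$,*
$$\mu_s^L\{u:uY=Y'\}\le3e^{-h}\qquad(Y,Y'\in X_d,\ L\ge Ch).$$

*Proof.* Let $\psi\ge0$ be supported on at most $e^h$ points of $X_d$. Integrating over level sets gives $\sum_i\|s_i\psi-\psi\|_1\ge2\varepsilon\|\psi\|_1$. Applying this to the push-forward of $1_F$, for $F\subseteq X_{d'}$, proves the first claim.

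Applying it to $\psi^2$ and using Cauchy–Schwarz gives $\langle\Delta_s\psi,\psi\rangle\ge\varepsilon^2\|\psi\|_2^2/k$. For a probability vector $p$, take $\psi=(p-e^{-h})_+$. With $\gamma=\varepsilon^2/4k^2$ we get
$$\|\mu_sp\|_2^2\le\langle\mu_sp,p\rangle\le\|p\|_2^2-\gamma\left(\|p\|_2^2-2e^{-h}\right).$$
Thus $\|\mu_s^t\delta_Y\|_2^2\le2e^{-h}+e^{-\gamma t}$. Split the walk into two halves and apply Cauchy–Schwarz. ∎

For $0<\alpha\le1$ we define three statements. Each asserts that, for suitable constants $k,c,C$, a random $k$-tuple $s$ has the stated property w.h.p.

- $\mathsf E(\alpha)$: $s$ is $(d,cd\log n,c)$-expanding for all $1\le d\le n^\alpha$.
- $\mathsf R(\alpha)$: $\operatorname{tr}_{X_d}\mu_s^{\lceil Cd\log n\rceil}\le n^{-cd}$ for all $1\le d\le n^\alpha$.
- $\mathsf G(\alpha)$: $s$ has gap $c$ in every irreducible $\pi$ with $1<\dim\pi\le n^{n^\alpha}$.

Theorem 2 is $\mathsf G(1)$. Lemma 3.1 shows that $\mathsf E(\alpha)\Rightarrow\mathsf R(\alpha)$.

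If $\alpha<1$, then $\mathsf G(\alpha)$ gives a gap in $X_d$ for all $d\le n^\alpha$, since the sign representation does not occur there. In that case $\mathsf G(\alpha)\Rightarrow\mathsf E(\alpha)$.

By concatenating tuples, we can assume that any fixed number of such statements hold for the same tuple.

**Lemma 3.2.** $\mathsf R(\alpha)\Rightarrow\mathsf G(\alpha)$.

*Proof.* We use the bound of Larsen and Shalev [LS, Theorem 1.3]. Uniformly over irreducible characters $\chi$ and permutations $u$ with at most $f$ fixed points, where $f\ge1$,
$$|\chi(u)|\le\chi(1)^{1-\frac{\log(n/f)}{2\log n}+o(1)}.\tag{3}$$

Let $c\le1$ and $C$ be as in $\mathsf R(\alpha)$. Let $\pi$ have character $\chi$ and dimension $D$, with $1<D\le n^{n^\alpha}$. Put
$$d=\Big\lceil\frac{\log D}{10\log n}\Big\rceil,\qquad L=\lceil Cd\log n\rceil,\qquad f=\max(2d,n^{1-c/2}).$$
Since $D\ge n-1$, we have $L=O(\log D)$.

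A permutation with at least $f$ fixed points fixes a proportion at least $(f/2n)^d$ of $X_d$. So these permutations have $\mu_s^L$-measure at most $(2n^{-c/2})^d\le D^{-c/30}$.

Now let $u$ have $b<f$ fixed points. If $b\le n^{1-c/2}$, then (3) gives $|\chi(u)|/D\le D^{-c/5}$.

Otherwise $\sqrt n<b<2d$, so $b\le n/2$ and $n^b\le D^{1/2}$. Regard $u$ as a fixed-point-free element of $S_{n-b}$. By Frobenius reciprocity, every constituent of $\chi|_{S_{n-b}}$ has degree at least $D/n^b\ge D^{1/2}$. Applying (3) to the constituents gives $|\chi(u)|/D\le D^{-1/6}$.

Hence $\operatorname{tr}_\pi\mu_s^L\le2D^{-c/30}$. By (1), $N_\pi(s,\varepsilon)\le D^{-c/60}$ for a small constant $\varepsilon$. Apply Lemma 2.1 and (2). ∎

**Lemma 3.3.** $\mathsf R(1/5)$ *holds. Hence so do $\mathsf G(1/5)$ and $\mathsf E(1/5)$.*

*Proof.* We use the exposure argument of Broder and Shamir [BS]. Take $k=2$, $d\le n^{1/5}$ and $L=\lceil d\log n\rceil$. Let $w$ be a nontrivial reduced word of length at most $L$. Follow $d$ independent uniform points under $w(s)$, one after another, revealing values of $s$ as they are needed.

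At most $K=d(L+1)$ points are visited. A trajectory starts at a previously visited point with probability at most $K/n$. When it is at a new point, its next move has not been revealed, because $w$ is reduced. That move reaches a previously visited point with probability at most $2K/n$.

So, given the earlier trajectories, each trajectory closes with probability at most $2(L+1)K/n\le n^{-1/3}$. Therefore
$$\mathbb E\operatorname{tr}_{X_d}w(s)\le\mathbb E\big(\operatorname{fix}w(s)/n\big)^d\le n^{-d/3}.$$
By Kesten's theorem, $\mathbb E\operatorname{tr}_{X_d}\mu_s^L\le n^{-cd}$. Apply Markov's inequality and sum over $d$. ∎

## 4. Trapped walks

Let $s$ be a tuple, and $a$ an element, in a group acting on a finite set. Fix an integer $\ell\ge1$ and put $R=\mu_s^\ell$. A *trap* is a nonempty set $F$ such that every $x\in F$ satisfies:

1. $R\{u:ux\in F\}\ge1/20$;
2. $ax\in F$ or $a^{-1}x\in F$.

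**Lemma 4.1.** *If $F\ne\emptyset$ and $\sum_i|s_iF\setminus F|+|aF\setminus F|\le|F|/20\ell$, then $F$ contains a trap.*

*Proof.* Repeatedly delete a point that violates one of the two conditions relative to the remaining set. Suppose that all points are deleted. Let $U$ consist of those deleted for violating condition 1, and let $U'=F\setminus U$.

The sets $U'$ and $aU'$ are disjoint. Indeed, if $x,ax\in U'$, the first of them to be deleted still satisfied condition 2. Thus $2|U'|\le|F\cup aF|$, which gives $|U|\ge19|F|/40$. Since $|uF\setminus F|\le|F|/20$ for $u$ in the support of $R$,
$$\langle R1_U,1_F\rangle\ge17|F|/40.$$

On the other hand, charge each pair in $U$ to the member deleted first. As $R$ is symmetric, this gives $\langle R1_U,1_U\rangle\le|U|/10$. As $R$ is positive semidefinite,
$$\langle R1_U,1_F\rangle^2\le\langle R1_U,1_U\rangle\langle R1_F,1_F\rangle\le|F|^2/10.$$
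This is a contradiction. ∎

On a trap $F$ we define a random walk. A *step* from $x$ draws $u$ from $R$ conditioned on $ux\in F$, and moves to $ux$. A *block* consists of $T$ steps followed by a move $a^\xi$. The *sign* $\xi$ is $+1$ if that move stays in $F$, and $-1$ otherwise.

Independent samples from $R$ will be called *free* steps. By condition 1:

> **Domination.** Given the past, the joint law of the next $t$ steps of a block is at most $20^t$ times the law of $t$ free steps.

In our applications $s$ is a $k$-tuple in $S_n$ with gap $\varepsilon$ in $X_4$. We always choose $\ell=\ell(k,\varepsilon)$ so large that
$$(1-\varepsilon/4k)^\ell\le e^{-10^5}.\tag{4}$$
Put $t_0=\lceil2\cdot10^{-4}\log n\rceil$. Then $20^{t_0}\le n^{0.01}$. The product of $t_0$ free steps sends each element of $X_4$ to a distribution within $n^{-20}$ of uniform at every point. The same is true of its inverse.

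**Lemma 4.2 (sampling).** *Let $u$ be the product of the last $t_0$ steps of a block, and condition on everything before these steps. Let $\Phi(u)$ be a sum of at most $n$ functions with values in $[0,1]$, each depending on the images under $u^{-1}$ of at most two fixed points. Let $M$ and $V$ be the mean and variance of $\Phi$ for a uniform permutation. Then*
$$\mathbb P(|\Phi(u)-M|\ge y)\le n^{0.01}(V+n^{-10})/y^2.$$

*Proof.* For free steps, expanding the square gives $\mathbb E(\Phi-M)^2\le V+n^{-10}$. Apply Markov's inequality and domination. ∎

We use two kinds of sum. For $\Phi=\sum_{z\in Z}\psi(u^{-1}z)$ we have $V\le M$, since this is sampling without replacement. For a sum over the ordered pairs $(z,\tau z)$ moved by an involution $\tau$ we have $V=O(n)$, since terms involving disjoint pairs have covariance $O(1/n)$.

## 5. Two ways of adding a generator

In this section $k$ and $\varepsilon$ are fixed, $\varepsilon'>0$ depends only on them, and $n$ is large in terms of them.

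### 5.1. Reusing one random permutation

**Proposition 5.1.** *Let $s$ be a $k$-tuple that has gap $\varepsilon$ in $X_4$ and is $(\lfloor d/2\rfloor,h,\varepsilon)$-expanding. Let $1\le m\le\min(n^{0.01},n/d)$ be an integer. Put*
$$\beta=d/n,\qquad J=mh,\qquad f=\lceil J/(20\log n)\rceil,$$
*and suppose that*
$$\max\big(n^{0.11},\ d(m^3\beta^2+n^{-0.3})\big)\le f\le d/7.\tag{5}$$
*Then for uniform $g\in S_n$, the tuple $(s,g)$ is $(d,10^{-4}J,\varepsilon')$-expanding with probability at least $1-n^{-2}$.*

*Proof.* By (5), $h\ge n^{0.1}$. Choose $\ell$ satisfying (4) and $\ell\ge10^5C$, with $C$ from Lemma 3.1. Put $T=\lceil10^{-5}h\rceil\ge t_0$ and $\varepsilon'=1/20\ell$.

Call $g$ *bad* if the conclusion fails. For bad $g$, Lemma 4.1 gives a trap $F\subseteq X_d$ with $\log|F|\le10^{-4}J$. Fix $Y_0\in F$. A *run* consists of $m$ blocks started at $Y_0$. Let $u_i$ be the product of the steps in block $i$, and let $\xi_i$ be its sign. Each entry $x$ of $Y_0$, called a *particle*, follows the path
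$$x_0=x,\qquad x_i=g^{\xi_i}u_ix_{i-1}.$$
An *edge* is a pair $(z,gz)$. At time $i$ the particle uses one edge, forwards or backwards, to pass from $u_ix_{i-1}$ to $x_i$. Given $g$, this edge is determined by $x_i$ and $\xi_i$.

**Step 1: most particles rarely share edges.** Call a particle *clean* if it never uses an edge twice, and never uses an edge that was used at two earlier times in the run. At a given time, different particles use different edges. So each edge is used by at most two clean particles.

Call the run *regular* if at most $f$ particles are not clean. We claim that this has probability $1-o(1)$.

At time $i$, let $B_1$ and $B_2$ be the sets of edges used at least once and at least twice before. Both have size at most $md$. Apply Lemma 4.2 to the number of particles sent to their tails, and to the number sent to their heads. Except with total probability $O(m^2n^{0.01-1/3})$, the number of particles using an edge of $B_j$ is at most $\beta|B_j|+dn^{-1/3}$, at every time and for $j=1,2$.

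In that case $|B_2|\le m(\beta md+dn^{-1/3})$ throughout. Since $m\beta\le1$, the total number of uses of edges in $B_2$ is at most
$$d(m^3\beta^2+2mn^{-1/3}).$$
By domination for the last $t_0$ steps, a given particle repeats one of its own edges with probability $O(m^2n^{-0.99})$. So with probability $1-o(1)$, at most $dn^{-1/2}$ particles do this. The claim now follows from (5).

**Step 2: a small trap forces many paths to merge.** Take two independent runs. By Cauchy–Schwarz, with probability at least $2^{-m-2}/|F|$ they are both regular and have the same signs and the same final tuple.

Fix $\lfloor d/2\rfloor$ particles. Given the first run and the past of the second, their positions at time $i$ agree in the two runs with probability at most $6\cdot20^Te^{-h}$. This follows from Lemma 3.1 and domination, with a factor $2$ for the sign. Hence the probability that at most $3f$ particles have different paths in the two runs is at most
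$$n^{3f}(6\cdot20^Te^{-h})^m\le e^{-J/2}.$$

Consequently the following event $\mathcal A$ has probability at least $2^{-m-3}/|F|$. The two sign sequences agree, and there are $f$ starting points such that:

- for each of these points, its two paths are different, have the same endpoint, and neither repeats an edge;
- no edge is used by more than four of these points.

The event $\mathcal A$ depends only on $g$ and the data $\mathbf w=(u_i,\xi_i,u_i',\xi_i')_{i\le m}$.

Now draw $\mathbf w$ using free steps and uniform signs, so that its law does not depend on $g$. Domination loses a factor of at most $(2\cdot20^T)^{2m}$. Thus, for every bad $g$,
$$\mathbb P_{\mathbf w}(\mathcal A)\ge\exp(-2\cdot10^{-4}J).\tag{6}$$

**Step 3: merging paths predict values of $g$.** We fix $\mathbf w$ and bound $\mathbb P_g(\mathcal A)$ by a reconstruction argument, as in [GT].

Suppose that $\mathcal A$ holds, and consider one of its starting points. Its two paths $(x_i)$ and $(x_i')$ use edges $E_1,\dots,E_m$ and $E_1',\dots,E_m'$. Let $t$ be the first time with $x_t\ne x_t'$. Then $E_i=E_i'$ for $i<t$, and $E_t\ne E_t'$. We mark one edge that can be computed from the others.

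- If $E_t$ is not on the second path, mark $E_t$. Follow the first path to $u_tx_{t-1}$. Follow the second path to the common endpoint, and then follow the first path backwards to $x_t$. This finds $E_t$ without using it.
- Otherwise $E_t=E'_{t'}$ for some $t'>t$, and we mark $E_t'$. Follow the first path through $E_t$. This finds $u_t'x'_{t-1}$ and $x'_{t'}$. Follow the second path backwards from $x'_{t'}$ to $x_t'$. This finds $E_t'$ without using it.

The computation is specified by the starting point and one of at most $m^2$ instructions. It reads at most $2m$ edges.

Join two starting points if the marked edge of one lies on a path of the other. The resulting graph has $f$ vertices and at most $3f$ adjacent pairs. So it has an independent set of size $f_1=\lceil f/7\rceil$. For such a set, the computations read at most $2mf_1$ edges and correctly predict $f_1$ further distinct edges.

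For a fixed choice of starting points and instructions, this happens with probability at most $(2/n)^{f_1}$, because $3mf_1\le n/2$. Therefore
$$\mathbb P_g(\mathcal A)\le\binom n{f_1}\Big(\frac{2m^2}n\Big)^{f_1}\le\Big(\frac{2em^2}{f_1}\Big)^{f_1}\le n^{-f/100}\le\exp(-5\cdot10^{-4}J).$$
Averaging over $\mathbf w$ and comparing with (6) gives $\mathbb P(g\text{ is bad})\le\exp(-3\cdot10^{-4}J)\le n^{-2}$. ∎

### 5.2. Comparing two nearby tuples

Proposition 5.1 gains nothing when $d$ is comparable to $n$. That range is handled by the following deterministic statement.

**Proposition 5.2.** *Let $s$ be a $k$-tuple with gap $\varepsilon$ in $X_b$ for all $b\le n^{0.999}$. Let $n^{0.999}\le d\le n$ and $\beta=d/n$. Let $\tau$ be an involution moving exactly $r$ points, where $n^{0.999}/2\le r\le n^{0.999}$. Then for every $a\in S_n$, at least one of $(s,a)$ and $(s,a\tau)$ is $(d,\frac1{100}\beta^2n\log n,\varepsilon')$-expanding.*

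*Proof.* Put $a'=a\tau$. Choose $\ell$ as in (4) and let $\varepsilon'=1/40\ell$. Suppose that both tuples fail, with witnesses $F,F'\subseteq X_d$. By Lemma 4.1, $F\times F'$ contains a trap for the tuple $((s_i,s_i))_i$ and the element $(a,a')$. Put
$$j=\beta^2r\ge n^{0.997}/2,\qquad T=\lceil10^{-5}j\log n\rceil.$$

The blocks define a Markov chain on this finite trap. Draw $(Y,Y')$ from a stationary distribution and perform one block. Let $u$ be the product of its steps and $\xi$ its sign. Define the matching
$$\sigma=\{(i,i'):Y_i=Y'_{i'}\},$$
and let $\sigma^*$ be the corresponding matching after the block. We also regard $\sigma$ as a function from $\{1,\dots,d\}$ to $\{0,\dots,d\}$, with value $0$ at unmatched indices.

Write $\mathrm H$ for Shannon entropy. Since $\sigma$ and $\sigma^*$ have the same law,
$$\mathrm H(\sigma^*\mid\sigma)=\mathrm H(\sigma\mid\sigma^*).\tag{7}$$
Also $\mathrm H(\sigma)\le\log|F\times F'|\le0.02\,\beta^2n\log n$.

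Put $\tau_\xi=a^{-\xi}a'^{\,\xi}$, so that $\tau_+=\tau$ and $\tau_-=a\tau a^{-1}$. Let $Z_\xi$ be the set of points moved by $\tau_\xi$. Then
$$(i,i')\in\sigma^*\iff uY_i=\tau_\xi uY'_{i'}.\tag{8}$$

**The number of new pairs.** By (8), $|\sigma^*\setminus\sigma|$ is the number of $z\in Z_\xi$ such that $z$ is an entry of $uY'$ and $\tau_\xi z$ is an entry of $uY$. For a fixed sign and a uniform permutation, this count has mean $j+O(1)$. Apply Lemma 4.2 to both signs with $y=n^{0.9}$. We obtain
$$\mathbb P(|\sigma^*\setminus\sigma|\ge j/2)=1-o(1),\qquad\mathbb E|\sigma^*\setminus\sigma|\le3j.\tag{9}$$

**The forward entropy is large.** Fix $(Y,Y')$ and a possible value of $\sigma^*$ with at least $j/2$ new pairs. By (8), this value prescribes $p=\lceil j/4\rceil$ disjoint pairs of points that $u$ must send to $2$-cycles of $\tau_\xi$.

By (4) and the gap in $X_{2p}$, a product of $T$ free steps sends a given $2p$-tuple to any given target with probability at most $2/|X_{2p}|$. There are at most $2r^p$ admissible targets. So this value of $\sigma^*$ has conditional probability at most
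$$20^T\cdot4(4r/n^2)^p\le n^{-0.24j}.$$
Together with (9), this gives
$$\mathrm H(\sigma^*\mid\sigma)\ge\mathrm H(\sigma^*\mid Y,Y')\ge0.2\,j\log n.\tag{10}$$

**The backward entropy is small.** Let $I=\{i:\sigma(i)\ne\sigma^*(i)\}$. By stationarity, $\mathbb E|\sigma\setminus\sigma^*|=\mathbb E|\sigma^*\setminus\sigma|$, so $\mathbb E|I|\le6j$. Since $d/j\le2n^{0.002}$, subadditivity and concavity of entropy give
$$\mathrm H(I)\le6j\log\frac{ed}{6j}\le0.012\,j\log n.\tag{11}$$

Let $p_i(\cdot\mid\sigma_{<i})$ be the conditional law of $\sigma(i)$ given the earlier values, chosen arbitrarily on histories of probability zero. Put
$$\tilde p_i=\Big(1-\frac1n\Big)p_i+\frac1{n(d+1)},\qquad\omega_i=-\log\tilde p_i(\sigma(i)\mid\sigma_{<i}).$$
Then $0\le\omega_i\le3\log n$. By the chain rule, $\mathbb E\sum_i\omega_i\le\mathrm H(\sigma)+2$.

For fixed $\sigma^*$ and $I$, the product $\prod_{i\in I}\tilde p_i(\sigma(i)\mid\sigma_{<i})$ defines a probability distribution on the functions that agree with $\sigma^*$ outside $I$. Gibbs' inequality therefore gives
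$$\mathrm H(\sigma\mid\sigma^*,I)\le\mathbb E\sum_{i\in I}\omega_i.$$

By (8), every $i\in I$ has $uY_i\in Z:=Z_+\cup Z_-$, and $|Z|\le2r$. The weights $\omega_i$ are determined before the block starts. Define $\psi$ to be $\omega_i/(3\log n)$ at the position occupied by the $i$th entry of $Y$ just before the last $t_0$ steps, and zero elsewhere. Lemma 4.2, applied to the sum over $Z$ with $y=n^{0.9}$, yields
$$\mathrm H(\sigma\mid\sigma^*,I)\le\frac{2r}n\big(\mathrm H(\sigma)+2\big)+O(n^{0.9}\log n).\tag{12}$$

Combining (7) with (10)–(12) gives $\mathrm H(\sigma)\ge0.09\,\beta^2n\log n$. This contradicts the upper bound on $\mathrm H(\sigma)$. ∎

## 6. Proof of Theorem 2

By Lemma 3.3 we have $\mathsf E(1/5)$, and we may assume that all our tuples have a gap in $X_4$.

**Reaching $n^{0.999}$.** Suppose that $\mathsf E(\alpha)$ holds with constant $c\le1$, where $1/5\le\alpha\le0.9989$. For $n^\alpha<d\le n^{\alpha+0.0001}$ take
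$$m=\lfloor n^{0.0001}\rfloor,\qquad h=c\lfloor d/2m\rfloor\log n.$$
By Lemma 3.1 the tuple is $(\lfloor d/2\rfloor,h,c)$-expanding. In Proposition 5.1 we have $f\asymp d$, $f\le d/7$ and $m^3\beta^2=o(1)$, so (5) holds.

A union bound over $d$ gives $\mathsf E(\alpha+0.0001)$, with one more generator. After a fixed number of repetitions we obtain $\mathsf E(0.999)$, and hence $\mathsf G(0.999)$.

**Reaching $n$, with a loss.** Let $\mathsf E_\theta$ be the statement that, for some $k$ and $c$, a random $k$-tuple is w.h.p.
$$\big(d,\ c(d/n)^\theta d\log n,\ c\big)\text{-expanding for all }1\le d\le n.$$
We prove $\mathsf E_1$. Take $s$ with the properties in $\mathsf E(0.999)$ and $\mathsf G(0.999)$. Let $r$ be a power of $2$ in the range of Proposition 5.2. Let $U\le S_n$ be an elementary abelian group of order $r$ that acts regularly on $r$ points and fixes the others.

Every nonidentity element of $U$ is an involution moving exactly $r$ points. So, for fixed $d\ge n^{0.999}$, each left coset of $U$ contains at most one $a$ for which $(s,a)$ fails to have the expansion in Proposition 5.2. A random $a$ therefore fails with probability at most $1/r$.

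Take a union bound over the powers of two $d\in[n^{0.999},n]$. Lemma 3.1 and $\mathsf E(0.999)$ cover the remaining $d$. This proves $\mathsf E_1$.

**Removing the loss.** We show that $\mathsf E_\theta\Rightarrow\mathsf E_{\theta-1/4}$ for $\theta\in\{1,\frac34,\frac12,\frac14\}$. Let $\beta_0>0$ be a small constant. For $d\le n^{0.999}$ use $\mathsf E(0.999)$. For $d\ge\beta_0n$ it is enough to decrease $c$.

For the remaining $d$, put $\beta=d/n$ and apply Proposition 5.1 with
$$m=\lfloor\beta^{-1/4}\rfloor,\qquad h=c'\beta^\theta d\log n,$$
where $c'$ is small enough that $\mathsf E_\theta$ supplies the hypothesis on $X_{\lfloor d/2\rfloor}$. Then $c''\beta^{3/4}d\le f\le d/7$, with $c''>0$ independent of $\beta_0$. Also $m^3\beta^2+n^{-0.3}\le2\beta^{5/4}$. So (5) holds if $\beta_0$ is small enough. Since $J\asymp\beta^{\theta-1/4}d\log n$, a union bound over $d$ gives $\mathsf E_{\theta-1/4}$.

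Four applications give $\mathsf E_0$, which is $\mathsf E(1)$. Lemmas 3.1 and 3.2 now give $\mathsf G(1)$. ∎

## 7. Classical groups

Let $G$ be $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\Omega_n^\pm(q)$, or $\Omega_n(q)$ with $nq$ odd. Let $V=\mathbb F_Q^n$ be the natural module, so $Q=q^2$ in the unitary case and $Q=q$ otherwise. We assume $n\ge n_0$, where $n_0$ is a large absolute constant. All constants in this section are absolute.

**Theorem 7.1.** *There are constants $k$ and $\varepsilon>0$ such that a random $k$-tuple in $G$ has gap $\varepsilon$ in $\ell^2(G)$ w.h.p.*

Put $\operatorname{supp}g=\min_{z\in\mathbb F_Q}\operatorname{rank}(g-z)$. This is subadditive and invariant under inversion. We use three known facts.

**(F1)** If $\chi$ is irreducible, then $|\chi(g)|/\chi(1)\le\chi(1)^{-c\operatorname{supp}(g)/n}$ (Larsen–Tiep [LT, Theorem 5.5]). They take the minimum over $z\in\overline{\mathbb F}_Q$, which changes the support by a factor of at most $2$.

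**(F2)** Every nontrivial irreducible representation has dimension at least $Q^{n/4}$ (Landazuri–Seitz [LaSe]).

**(F3)** If $W\le V$ has dimension $t\le(n-3)/2$, then every orbit on $V\setminus W$ of the pointwise stabiliser of $W$ has size at least $Q^{n-t-3}$. This is [LT, Lemma 2.4], with a factor $2$ allowed for passing from $\mathrm{SO}$ to $\Omega$.

### 7.1. A trace inequality

The next lemma lets us discard a small part of the walk while keeping a lower bound on traces.

**Lemma 7.2.** *Let $s$ be a tuple, and $a$ an element, in a finite group with a finite-dimensional unitary representation $\pi$. Let $T\ge1$, $0<\varepsilon\le10^{-4}$ and $\lambda=10^{-3}\exp(-10^4\varepsilon T)$. Let $0\le\nu\le\mu_s^T$ be a symmetric measure of mass at least $1-p$, where $p\le\lambda/10$. Then for even $m\ge2$,*
$$\operatorname{tr}_\pi\Big(\nu\,\frac{a+a^{-1}}2\Big)^m\ge\lambda^mN_\pi((s,a),\varepsilon)-p^{m/2}.$$

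*Proof.* Let $A$ and $B$ be the operators of $(a+a^{-1})/2$ and $\nu$. They are self-adjoint contractions, and $\|B-\mu_s^T\|\le p$. Thus $-p\le B\le1$, and so $B^2\le(1-p)B+p$.

Suppose that $BAx=zx$ with $z\notin\mathbb R$, and put $y=Ax$. Then $\langle By,y\rangle=z\langle x,Ax\rangle$. Both inner products are real, so both vanish. Hence $|z|^2\|x\|^2=\|By\|^2\le p\|x\|^2$. Thus non-real eigenvalues of $BA$ have modulus at most $\sqrt p$.

Let $E$ be the spectral subspace of $\Delta_{(s,a)}$ for $[0,\varepsilon]$. Since $m$ is even, it remains to find $\dim E$ real eigenvalues of $BA$ exceeding $\lambda$.

Let $P$ be the spectral projection of $B$ for $[4\lambda,1]$. A unit vector $v\in E$ is within $0.01$ of its projection $v'$ to the spectral subspace $\Delta_s\le10^4\varepsilon$. We can write $v'=\mu_s^Tx$ with $\|x\|\le10^{-3}/\lambda$. Then $\|(1-P)v'\|\le(4\lambda+p)\|x\|\le0.005$, so $\|v-Pv\|\le0.015$. Since $\langle Av,v\rangle\ge1-\varepsilon$, it follows that $\dim PE=\dim E$, and that $\langle Ay,y\rangle\ge\frac12\|y\|^2$ for $y\in PE$.

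We may assume that $B$ is invertible: replace its zero eigenvalues by a small positive number, and let that number tend to zero at the end. Let $E_-$ be the negative spectral subspace of $B$, and put $K(t)=A-tB^{-1}$. For $y\in PE$ and $y'\in E_-$,
$$\langle K(\lambda)(y+y'),y+y'\rangle\ge\tfrac14\|y\|^2-2\|y\|\|y'\|+9\|y'\|^2.$$
The right side is positive definite. So $K(\lambda)$ has at least $\dim E+\dim E_-$ positive eigenvalues. For large $t$, $K(t)$ has exactly $\dim E_-$ positive eigenvalues. By continuity,
$$\sum_{t>\lambda}\dim\ker K(t)\ge\dim E.$$
Finally, $\ker K(t)=\ker(BA-t)$. ∎

### 7.2. The action on vectors

We begin with exposure estimates of the kind used in [EJ].

**Lemma 7.3.** *Let $1\le m\le n/40$, and let $v\in V$ and $b_1,b_2,g\in G$ be independent and uniform.*

*(a) If $w$ is a reduced word of length $m$ in $b_1,b_2$, then $\mathbb P(wv\in\mathbb F_Qv)\le Q^{-n/2}$.*

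*(b) If $w=g^{\xi_m}u_m\cdots g^{\xi_1}u_1$, with fixed signs $\xi_i$ and fixed $u_i\in G$ of support at least $n/4$, then $\mathbb P(wv=v)\le Q^{-n/8}$.*

*Proof.* Reveal values of the random elements as they are needed. Suppose that such an element, or its inverse, is applied to a vector outside the subspace on which it is already known. By (F3), each answer has conditional probability at most $Q^{m+3-n}$.

(a) Let $v=v_0,v_1,\dots,v_m$ be the trajectory. As long as these vectors are linearly independent, each query is of the above kind, since $w$ is reduced. So independence fails with probability at most $(m+1)Q^{2m+3-n}\le Q^{-n/2}$.

(b) Put $v_0=v$, $z_i=u_iv_{i-1}$ and $v_i=g^{\xi_i}z_i$. Suppose that $v_0,z_1,\dots,v_{i-1},z_i$ are linearly independent, with span $W$. Then the query for $v_i$ is of the above kind.

Independence can fail on appending $v_i,z_{i+1}$ only if $(x+yu_{i+1})v_i\in W$ for some scalars $(x,y)\ne(0,0)$. Each such operator has rank at least $n/4$. So at most $Q^{2+2m+3n/4}$ values of $v_i$ cause failure. The same bound covers the first pair $v_0,z_1$ and the last vector $v_m$. The total failure probability is at most $(m+1)Q^{3m+5-n/4}\le Q^{-n/8}$. ∎

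**Lemma 7.4.** *There is $c_1\in(0,1)$ with the following property. Fix an integer $K\ge1$, let $n_0$ be large in terms of $K$, and put $T=K+\lceil\log Q\rceil$. Then w.h.p. a random pair $b=(b_1,b_2)$ satisfies*
$$\mu_b^T\{u:\operatorname{supp}u<n/4\}\le2e^{-c_1T}.$$

*Proof.* Let $w$ be a nontrivial reduced word of length at most $T$. We find a bound $\eta$ for $\mathbb P_b(\operatorname{supp}w(b)<n/4)$.

Suppose first that $\log Q\le\sqrt n$, so that $T\le n/40$. If $\operatorname{supp}w<n/4$, then $wv\in\mathbb F_Qv$ for a proportion at least $Q^{-n/4}$ of the vectors. By Lemma 7.3(a) we can take $\eta=Q^{-n/4}$.

Suppose next that $\log Q>\sqrt n$. Let $\mathbf G$ be the corresponding connected simple algebraic group over $\mathbb F_q$. It is generated by its root subgroups over $\mathbb F_q$, twisted in the non-split cases. These are parametrised by affine spaces through polynomials of bounded degree, and their $\mathbb F_q$-points lie in $G$. By dimension, some product of $O(n^2)$ of them is dense. We obtain a dominant polynomial map $t\mapsto x(t)$ from an affine space to $\mathbf G$, taking $\mathbb F_q$-points into $G$. Both $x(t)$ and $x(t)^{-1}$ have degree $O(n^2)$.

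By Borel's theorem [Bo], the word map $w:\mathbf G^2\to\mathbf G$ is dominant. A generic element of $\mathbf G$ has $n$ distinct eigenvalues. So, for each fixed $b$, the discriminant of the characteristic polynomial of $w(b_1x(t),b_2x(t'))$ is a nonzero polynomial in $(t,t')$, of degree $O(n^4T)$.

By the Schwartz–Zippel lemma it vanishes at a random $\mathbb F_q$-point with probability $O(n^4T/q)\le Q^{-1/4}$. The pair $(b_1x(t),b_2x(t'))$ is uniform when $b$ is, so we can take $\eta=Q^{-1/4}$.

In both cases $\eta\to0$ as $|G|\to\infty$, and $\sqrt\eta\le e^{-T/10}$. By Markov's inequality, the nontrivial words contribute at most $\sqrt\eta$ w.h.p. Kesten's theorem bounds the contribution of the trivial word. ∎

**Proposition 7.5.** *For some constants $c,\varepsilon>0$, a random triple $s$ satisfies $N_V(s,\varepsilon)\le Q^{-cn}$ w.h.p.*

*Proof.* Write $s=(b,g)$, with $b$ and $T$ as in Lemma 7.4. Let $\nu$ be the restriction of $\mu_b^T$ to the elements of support at least $n/4$. In Lemma 7.2 take $p=2e^{-c_1T}$ and $\varepsilon=10^{-4}c_1/8$. For a large enough constant $K$ we have $p\le\lambda/10$ and $\sqrt p/\lambda\le e^{-c_1T/4}$. Also $\lambda^{-1}\le Q^C$.

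Let $m=2\lfloor\gamma n\rfloor$, with $0<\gamma\le1/80$. For the permutation representation on $V$, the trace in Lemma 7.2 is nonnegative. By Lemma 7.3(b) its expectation over $g$ is at most $Q^{-n/8}$. Hence w.h.p.
$$N_V(s,\varepsilon)\le Q^{Cm-n/16}+e^{-c_1Tm/4}.$$
Choose $\gamma$ to be a small enough constant. ∎

### 7.3. Comparing two nearby tuples

Fix a triple $s$ as in Proposition 7.5. By (1) there are constants $\kappa\in(0,1/100)$ and $C$ such that, with the new value $T=\lceil Cn\log Q\rceil$,
$$\mathbb E_{v\in V}\|\mu_s^T\delta_v\|_2^2=\operatorname{tr}_V\mu_s^{2T}\le2Q^{-10\kappa n}.$$
Call $v$ *good* if $\|\mu_s^T\delta_v\|_\infty\le Q^{-3\kappa n}$. All but a proportion $Q^{-3\kappa n}$ of the vectors are good. The same holds in the dual module $V^*$, which has the same permutation character.

Let $\mathcal P$ be the set of lines in $V$, and let $\varphi(g)$ be the proportion of lines fixed by $g$. Counting eigenvectors gives
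$$\varphi(g)\le Q^{1-\operatorname{supp}g},\qquad\text{and}\qquad\varphi(g)\ge Q^{-1-\operatorname{supp}g}\ \text{ if }\operatorname{supp}g<n.\tag{13}$$

**Proposition 7.6.** *There is $\varepsilon>0$ such that w.h.p. a uniform $a\in G$ satisfies*
$$N_{\mathcal P^d}((s,a),\varepsilon)\le Q^{-\kappa nd/20}\qquad\text{for all }1\le d\le\kappa n/8.$$

*Proof.* Fix $d$, and call $a$ *bad* if the inequality fails. Put $m=2d$ and $r=2\lfloor\kappa n/4d\rfloor$, so that $\kappa n/2\le mr\le\kappa n$. Call $\tau\in G$ *good* if $\tau-1$ has rank $r$, and all nonzero vectors in its image and in the image of its transpose are good.

**Claim.** If $\tau_+=\tau$ and $\tau_-=a\tau^{-1}a^{-1}$ are good, then $a$ and $a'=a\tau$ are not both bad.

Let $u_1,\dots,u_m$ have law $\mu_s^T$, and let $\xi_1,\dots,\xi_m$ be uniform signs, all independent. Starting from $w_0=w_0'=1$, put
$$w_i=a^{\xi_i}u_iw_{i-1},\qquad w_i'=a'^{\,\xi_i}u_iw'_{i-1},\qquad\sigma_i=w_i^{-1}w_i'.$$
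Then $\sigma_i=\gamma_i\sigma_{i-1}$, where $\gamma_i=(u_iw_{i-1})^{-1}\tau_{\xi_i}(u_iw_{i-1})$. Hence
$$\operatorname{rank}(\sigma_i-1)=\operatorname{rank}\big((\gamma_i-1)-(\sigma_{i-1}^{-1}-1)\big).$$
This rank changes by at most $r$ at each step, so it never exceeds $\kappa n$. It increases by exactly $r$ if the images of $\gamma_i-1$ and $\sigma_{i-1}^{-1}-1$ meet trivially, and the same holds for their transposes.

Condition on the past and on $\xi_i$. Note that $u_i^{-1}$ has the same law as $u_i$. By goodness, each of the two intersections is nontrivial with probability at most $Q^rQ^{\kappa n}Q^{-3\kappa n}\le Q^{-\kappa n}$.

If at most $m/4$ steps fail to increase the rank by $r$, then
$$\operatorname{supp}w_m+\operatorname{supp}w_m'\ge\operatorname{supp}\sigma_m=\operatorname{rank}(\sigma_m-1)\ge\kappa n/4.$$
By (13),
$$\mathbb E\,\varphi(w_m)^d\varphi(w_m')^d\le Q^{2d-\kappa nd/4}+2^m(2Q^{-\kappa n})^{m/4}\le Q^{-\kappa nd/5}.\tag{14}$$

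Now let $G\times G$ act on $\mathcal P^d\times\mathcal P^d$, with the diagonal copy of $s$ and the element $(a,a')$. The left side of (14) is the trace in Lemma 7.2, with $p=0$. By the triangle inequality, the operator $\Delta$ of this tuple is at most
$$2\big(\Delta_{(s,a)}\otimes1+1\otimes\Delta_{(s,a')}\big).$$
Lemma 7.2, applied with $4\varepsilon$, therefore gives
$$N_{\mathcal P^d}((s,a),\varepsilon)\,N_{\mathcal P^d}((s,a'),\varepsilon)\le\big(10^3e^{4\cdot10^4\varepsilon T}\big)^{2d}Q^{-\kappa nd/5}\le Q^{-\kappa nd/10},$$
provided that $\varepsilon$ is small and $n_0$ is large. This proves the claim.

Next we construct a subgroup $U\le G$ of order at least $Q^{n/4}$, all of whose nonidentity elements $\tau$ have $\operatorname{rank}(\tau-1)=r$.

The group $G$ contains a copy of $\mathrm{SL}(W)$ with $\dim W=\lfloor n/2\rfloor-1$. It acts on $V$ as the direct sum of $W$, its dual (conjugate dual in the unitary case), and a trivial module. Write $W=W_1\oplus W_2$ with $\dim W_1=r/2$. Identify $W_2$ with an extension field of $\mathbb F_Q$, and fix a linear injection $\iota:W_1\to W_2$. The maps
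$$(x,y)\mapsto(x,\,y+z\,\iota(x)),\qquad z\in W_2,$$
form the required subgroup.

Choose $\tau$ uniformly from a uniformly random conjugate of $U$, independently of $a$. By (F3), orbits of nonzero vectors in $V$, and likewise in $V^*$, have size at least $Q^{n-3}$. So, given $\tau\ne1$, each of $\tau_\pm$ fails to be good with probability at most $2Q^{r+3-3\kappa n}\le Q^{-\kappa n}$.

Cauchy–Schwarz over the cosets of each conjugate of $U$, followed by the claim, gives
$$\mathbb P(a\text{ is bad})^2\le\mathbb P(a\text{ and }a\tau\text{ are bad})\le Q^{-n/4}+2Q^{-\kappa n}.$$
A union bound over $d$ completes the proof. ∎

*Proof of Theorem 7.1.* Let $s'=(s,a)$ be as in Proposition 7.6. Let $\pi$ be a nontrivial irreducible representation, of dimension $D$, and put
$$d=\min\Big(\lfloor\kappa n/8\rfloor,\ \Big\lceil\frac{\log D}{n\log Q}\Big\rceil\Big).$$
By (F2), $Q^{n/4}\le D\le Q^{n^2}$, so $\log D\asymp nd\log Q$. By (1) there is $L=O(\log D)$ such that
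$$\mathbb E_{u\sim\mu_{s'}^L}\varphi(u)^d\le2Q^{-\kappa nd/20}.$$
By (13) and Markov's inequality,
$$\mu_{s'}^L\{u:\operatorname{supp}u\le\kappa n/50\}\le Q^{-\kappa nd/50}\le D^{-c}.$$
For all other $u$, (F1) gives $|\operatorname{tr}_\pi u|\le D^{-c}$. Hence $\operatorname{tr}_\pi\mu_{s'}^L\le2D^{-c}$.

By (1), $N_\pi(s',\varepsilon')\le D^{-c/2}$ for a small constant $\varepsilon'>0$ and all nontrivial irreducible $\pi$. Lemma 2.1 and (2) finish the proof. ∎

## 8. Proof of Theorem 1

We use the classification of finite simple groups. The sporadic groups do not affect an asymptotic statement.

For $A_n$, condition the tuple in Theorem 2 on all its entries being even. This event has the fixed probability $2^{-k}$, so the conclusion still holds w.h.p. Every nontrivial irreducible representation of $A_n$ occurs in the restriction of an irreducible representation of $S_n$ of dimension greater than $1$. So the tuple has gap $\varepsilon$ in $\ell^2(A_n)$.

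The simple classical groups of dimension at least $n_0$ are quotients of the groups in Theorem 7.1, and a gap passes to quotients.

The remaining groups are of Lie type, with rank bounded by an absolute constant. For these, [BGGT, Theorem 1.2] states that a random pair has a gap depending only on the rank, with probability $1-O(|G|^{-\delta})$, where $\delta>0$ and the implied constant depend only on the rank.

Take the largest $k$ and the smallest $\varepsilon$ from the three cases. ∎
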